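\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Nor}{\mathrm{N}}
\newcommand{\Cen}{\mathrm{Z}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Nm}{Nm}
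\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}

\title{Integral group rings do not determine Burnside rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct finite solvable groups $G$ and $H$ with isomorphic integral group rings such that $G$ has more subgroups, more conjugacy classes of subgroups, and more automorphisms than $H$. Hence the integral group ring of a finite group determines neither its Burnside ring, nor its table of marks, nor its subgroup lattice.

The isomorphism lifts to the sphere spectrum. It follows that the two groups have equivalent categories of representations in every presentable stable $\infty$-category, although their categories of genuine equivariant spectra are inequivalent.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

Higman \cite{higman} raised the following question in 1940. If two finite groups $G$ and $H$ have isomorphic integral group rings, must they be isomorphic? He proved this for abelian groups. Whitcomb \cite{whitcomb} later did so for metabelian groups, and Roggenkamp and Scott \cite{rs} for nilpotent ones. The question became known as the \emph{isomorphism problem}, and it was answered in the negative by Hertweck \cite{hertweck} with a pair of groups of order $2^{21}97^{28}$.

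There remains the problem of deciding \emph{which invariants} of $G$ can be recovered from $\ZZ G$ (see the surveys \cite{sandling,mdr}). A great deal can. The ring $\ZZ G$ determines the character table and the lattice of normal subgroups \cite{sandling}, as well as the chief series \cite{klst}. It also determines the number of conjugacy classes of cyclic subgroups, this being the number of simple components of $\QQ G$.

Much less is known about arbitrary subgroups. These are organized by the \emph{Burnside ring} $\Omega(G)$, the Grothendieck ring of finite $G$-sets, and so one asks whether there is an implication
\begin{equation}\label{eq:question}
\ZZ G\cong\ZZ H\quad\Longrightarrow\quad\Omega(G)\cong\Omega(H).
\end{equation}
A counterexample to the isomorphism problem does not by itself decide this, because non-isomorphic groups can have isomorphic Burnside rings. The first such groups were found by Th\'evenaz \cite{thevenaz}; see also \cite{klr}. Since his groups are metabelian, they show that the converse of \eqref{eq:question} is false. To our knowledge \eqref{eq:question} itself has been open, even if one only asks for the two Burnside rings to have the same rank.

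In this paper we show that \eqref{eq:question} fails in this strongest sense. Let $\ell$ be an odd prime, and let $p$ be a prime which is congruent to $1$ modulo $\ell$ but not modulo $\ell^2$. We construct groups $G$ and $H$ of order $\ell^{11}p^n$ with the following properties.
\begin{enumerate}
\item The rings $\ZZ G$ and $\ZZ H$ are isomorphic (Theorem~\ref{thm:iso}).
\item The group $G$ has more subgroups, and more conjugacy classes of subgroups, than $H$ (Theorem~\ref{thm:count}).
\item We have $|\Aut(G)|=(\ell-1)\,|\Aut(H)|$ (Theorem~\ref{thm:aut}).
\end{enumerate}
Thus \emph{the integral group ring determines neither the Burnside ring, nor the table of marks, nor the subgroup lattice, nor the order of the automorphism group.} We note in passing that the groups have odd order, a case of the isomorphism problem listed in \cite[Problem~1]{mdr}.

One might hope to recover the lost information by working over a more universal ground ring. This does not help: the spherical group rings $\Sph[G]$ and $\Sph[H]$ are equivalent as well (Theorem~\ref{thm:sphere}). On the other hand, a variant of the count in (ii) shows that the Mackey functors and the genuine equivariant spectra of the two groups form inequivalent categories (Corollary~\ref{cor:genuine}).

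Let us describe the method. Both groups are semidirect products of a $p$-group $N$ by an $\ell$-group $K$, and the two actions differ by an automorphism $\beta$ of a quotient $B$ of $K$. Twisting a fiber product in this way is the approach to the isomorphism problem developed by Roggenkamp, Scott, and Kimmerle; see \cite{kr}. The idea of producing a second group basis by multiplying one generator by a unit is due to Mazur \cite{mazur} and Hertweck \cite{hertweck}, and passing from local to global units by means of elementary matrices is also a standard tool in this subject. Hertweck's unit induces an outer automorphism of a normal subgroup. Ours centralize a normal subgroup, and each is defined only after inverting a prime.

The main difficulty is to compare the numbers of subgroups, since neither can be computed. We write their difference as a sum, indexed by the subgroups $T$ of $B$, of products of two factors. The first factor depends only on $K$. It measures how differently $T$ and $\beta(T)$ lift to $K$, and it takes both signs. The second counts the $T$-invariant subgroups of $N$. We choose $K$ so that the first factor is positive on one subgroup $L$ and vanishes on all subgroups of smaller order. We then let $N$ vary in a family for which the conjugates of $L$ asymptotically dominate all remaining terms.

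The paper is organized as follows. In \S\ref{sec:review} we fix notation and introduce the three numerical invariants to be compared. In \S\ref{sec:K} we construct $K$ and $\beta$ and study lifts of subgroups. In \S\ref{sec:groups} we construct $N$, $G$, and $H$. In \S\ref{sec:iso} we prove that the integral group rings are isomorphic. In \S\ref{sec:count} we count subgroups and settle \eqref{eq:question}, and in \S\ref{sec:aut} we count automorphisms. In \S\ref{sec:sphere} we pass to stable homotopy theory.

\section{Review of Burnside rings and Mackey functors}
\label{sec:review}

In this section we fix conventions and recall the few facts about Burnside rings and Mackey functors that we use. Commutators are $[g,h]=ghg^{-1}h^{-1}$. For a finite group $\Gamma$ we write $\Gamma'$ for the commutator subgroup, $\Cen(\Gamma)$ for the center, $k(\Gamma)$ for the number of conjugacy classes, and $\Nor_\Gamma(X)$ for the normalizer of a subgroup $X$. There are $|\Gamma|\,k(\Gamma)$ pairs of commuting elements in $\Gamma$. Each subgroup $X$ gives an idempotent
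\[
\widehat X=\frac1{|X|}\sum_{x\in X}x\in\QQ\Gamma .
\]

\begin{defn}
For a finite group $\Gamma$, let $s_0(\Gamma)$ be the number of subgroups, let $s_1(\Gamma)$ be the number of conjugacy classes of subgroups, and let
\[
s_2(\Gamma)=\sum_{(X)}k\big(\Nor_\Gamma(X)/X\big),
\]
where the sum runs over the conjugacy classes of subgroups.
\end{defn}

The \textbf{Burnside ring} $\Omega(\Gamma)$ is the Grothendieck ring of finite $\Gamma$-sets. It has the transitive $\Gamma$-sets as a $\ZZ$-basis, so its rank is $s_1(\Gamma)$. The \textbf{table of marks} records the number of fixed points of each subgroup on each transitive $\Gamma$-set, and is a square matrix of size $s_1(\Gamma)$.

The number $s_2(\Gamma)$ is the dimension of the center of the semisimple algebra
\begin{equation}\label{eq:mackey}
\prod_{(X)}\QQ\big[\Nor_\Gamma(X)/X\big].
\end{equation}
The category of rational Mackey functors for $\Gamma$ is equivalent to the category of modules over this algebra. The homotopy category of rational genuine $\Gamma$-spectra is equivalent to the category of $\ZZ$-graded modules over it. For both statements see \cite[Appendix~A]{gm}, and for the first also \cite{tw}. They are only needed for Corollary~\ref{cor:genuine}.

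In a direct product of two groups of coprime orders, every subgroup and every automorphism is a product. Hence $s_0,s_1,s_2$, and $|\Aut(-)|$ are multiplicative on such products.

\section{Lifting subgroups along an extension of $\ell$-groups}
\label{sec:K}

In this section we construct a surjection of $\ell$-groups $K\to B$ and an automorphism $\beta$ of $B$. The aim is Proposition~\ref{prop:weights}, which compares the lifts of a subgroup $T\leq B$ with those of $\beta(T)$. From now on $\ell$ is an odd prime.

We begin with the group of order $\ell^4$
\[
L=\gen{\,b,e,f\mid b^{\ell^2}=e^\ell=f^\ell=[b,e]=[b,f]=1,\ [e,f]=b^\ell\,}.
\]
Its center is $\gen b$. Put $v=b^\ell$, and let $\lambda\colon L\to\ZZ/\ell$ be the homomorphism with $\lambda(b)=1$ and $\lambda(e)=\lambda(f)=0$. Since $L'=\gen v$ is central of odd order $\ell$, the $\ell$-th power map is a homomorphism. Thus $g^\ell=v^{\lambda(g)}$ for all $g\in L$.

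Next, consider the abelian group
\[
A=(\ZZ/\ell^2)\,a\oplus(\ZZ/\ell^2)\,y\oplus(\ZZ/\ell)\,c\oplus(\ZZ/\ell)\,d\oplus(\ZZ/\ell)\,r
\]
and put $w=\ell a$ and $z=\ell y$. We define endomorphisms $\bb,\be,\bff$ of $A$ by their values on the generators:
\[
\begin{array}{c|ccccc}
 &a&y&c&d&r\\ \hline
\bb&y&0&r&w&0\\
\be&0&0&w&0&z\\
\bff&r&0&0&0&0
\end{array}
\]
In particular $\bb(w)=z$ and $\be(w)=\bff(w)=0$.

\begin{lem}\label{lem:module}
There is an action of $L$ on $A$ in which $b,e,f$ act as $1+\bb$, $1+\be$, $1+\bff$. The element $v$ sends $a$ to $a+z$ and fixes the other four generators.
\end{lem}
\begin{proof}
The only non-zero products of two of $\bb,\be,\bff$ are the following, each of which kills all generators but the one shown:
\[
\bb^2\colon d\mapsto z,\qquad \bb\be=\be\bb\colon c\mapsto z,\qquad \be\bff\colon a\mapsto z.
\]
All products of three vanish. Moreover $\ell\bb=\be\bff$ and $\ell\be=\ell\bff=0$. Hence $1+\bb$ commutes with $1+\be$ and $1+\bff$, and the latter two have order $\ell$. As $\ell$ divides $\binom\ell2$, we get $(1+\bb)^\ell=1+\be\bff$, which has order $\ell$. Finally,
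\[
(1+\be)(1+\bff)=(1+\be\bff)(1+\bff)(1+\be).\qedhere
\]
\end{proof}

\begin{con}\label{con:K}
Let $K=A\rtimes L$, a group of order $\ell^{11}$. From here on we write $A$ multiplicatively, so that $w=a^\ell$ and $z=y^\ell$. We extend $\lambda$ to $K$ by zero on $A$ and put $K_0=\ker\lambda$. The subgroup $D=A^\ell=\gen{z,w}$ is normal in $K$, and we let
\[
\pi\colon K\to B=K/D
\]
be the projection. The group $B$ has order $\ell^9$. We keep the names $b,v,y$, and $L$ for their images in $B$, and write $\lambda$ also for the induced homomorphism on $B$.
\end{con}

We will use the chain of subgroups
\[
D_0=1,\quad D_1=\gen z,\quad D_2=\gen{z,w}=D,\quad D_3=\gen{z,w,r},\quad D_4=\gen{z,w,r,y}.
\]
Let $(z_i,w_i)$ for $i=1,2,3,4$ denote the pairs $(z,w)$, $(w,d)$, $(r,c)$, $(y,a)$. Thus $D_i$ is generated by $D_{i-1}$ and $z_i$.

\begin{lem}\label{lem:K}
The groups $K$ and $B$ have the following properties.
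\begin{enumerate}
\item The center of $K$ is $\gen y$, and $[v,a]=z$.
\item Each $D_i$ is normal in $K$. Modulo $D_{i-1}$, the elements $z_i$ and $w_i$ generate an elementary abelian group of order $\ell^2$, the element $z_i$ is central, and
\[
xw_ix^{-1}\equiv w_iz_i^{\lambda(x)}\qquad\text{for all }x\in K.
\]
In particular, $D$ is central in $K_0$.
\item The element $v$ is central in $B$, and $x^\ell=v^{\lambda(x)}$ for all $x\in B$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The formula $[v,a]=z$ is part of Lemma~\ref{lem:module}. Every non-trivial normal subgroup of $L$ contains $v$, so $L$ acts faithfully on $A$. Hence $\Cen(K)$ is the group of $L$-fixed points in $A$. The kernel of $\bb$ is $\gen{y,r}$, and since $\be(r)=z$, the fixed points form the subgroup $\gen y$.

(ii) This is read off from the table.

(iii) Any product of two of $\bb,\be,\bff$ vanishes on $A/D$. Hence $v$ acts trivially on $A/D$, and it is central in $B$. For the same reason the operator $1+g+\dots+g^{\ell-1}=(g-1)^{\ell-1}$ vanishes on the $\FF_\ell$-vector space $A/D$ for every $g\in L$. Thus $(ug)^\ell=g^\ell=v^{\lambda(g)}$ for $u\in A/D$.
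\end{proof}

In $B$ the element $y$ is central of order $\ell$, and $\lambda(y)=0$. We therefore have an automorphism
\[
\beta\colon B\to B,\qquad x\mapsto xy^{\lambda(x)},
\]
which preserves $\lambda$ and is the identity on its kernel. A subgroup of $K$ or $B$ is called \textbf{transverse} if $\lambda$ does not vanish on it. By Lemma~\ref{lem:K}(iii), transverse subgroups of $B$ contain $v$. The next two lemmas show that $\beta$ can be lifted over small transverse subgroups, but not over $L$.

\begin{lem}\label{lem:small}
Let $T\leq B$ be transverse of order at most $\ell^3$. There is an isomorphism $F\colon\pi^{-1}(T)\to\pi^{-1}(\beta T)$ with $\pi F=\beta\pi$.
\end{lem}
\begin{proof}
Choose $x_0\in T$ with $\lambda(x_0)=1$; it has order $\ell^2$. If $|T|=\ell^3$, choose $g\in T\setminus\gen v$ with $\lambda(g)=0$. Then $g$ has order $\ell$, we have $T=\gen{x_0}\rtimes\gen g$, and $gx_0g^{-1}=x_0^{1+\ell\kappa}$ for some integer $\kappa$. If $|T|=\ell^2$, put $g=1$ and $\kappa=0$. In both cases
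\[
(x_0^ig^j)(x_0^{i'}g^{j'})=x_0^{i+i'+\ell\kappa ji'}g^{j+j'}.
\]
For $x\in K$ with $\pi(x)=x_0^ig^j$ we set $F(x)=xy^iw^{-\kappa j}$. Let $\pi(x')=x_0^{i'}g^{j'}$. By Lemma~\ref{lem:K}(ii) we have $w^{-\kappa j}x'=x'w^{-\kappa j}z^{\kappa ji'}$, whence
\[
F(x)F(x')=xx'\,y^{i+i'+\ell\kappa ji'}\,w^{-\kappa(j+j')}=F(xx').
\]
The homomorphism $F$ satisfies $\pi F=\beta\pi$ and is the identity on $D$. So it is an isomorphism onto $\pi^{-1}(\beta T)$.
\end{proof}

\begin{defn}
An \textbf{abelian pair} is a pair $(Q,E)$ of subgroups of $K$ such that $Q$ is transverse and $E'\leq Q\leq E$.
\end{defn}

\begin{lem}\label{lem:obstruction}
Let $(Q,E)$ be an abelian pair such that $\pi(E)$ is conjugate to $\beta^j(L)$ for some $j\not\equiv0\pmod\ell$. Then $z\in Q$.
\end{lem}
\begin{proof}
After conjugating we may assume that $\pi(E)=\beta^j(L)$. Then $E$ meets the cosets $eD$ and $fD$. Since $D$ is central in $K_0$, it follows that $v=[e,f]$ lies in $E'$, and hence in $Q$.

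The group $Q$ also contains an element $x$ with $\lambda(x)=1$. It has the form $x=y^jug$ with $u\in D$, $g\in L$, and $\lambda(g)=1$. Writing $gug^{-1}=uz^n$, we find
\[
x^\ell=z^j\cdot u^\ell z^{n\ell(\ell-1)/2}\cdot g^\ell=z^jv.
\]
Thus $z^j\in Q$.
\end{proof}

\begin{defn}
A \textbf{weight} is a function $\omega$ from abelian pairs to non-negative real numbers such that $\omega(Q,E)$ depends only on $|Q|$ and the isomorphism type of $E/Q$, and such that $\omega(Q,Q)>0$. For a transverse subgroup $T\leq B$ we put
\[
n_\omega(T)=\sum_{(Q,E),\ \pi(E)=T}\omega(Q,E).
\]
\end{defn}

The number $n_\omega(T)$ only depends on the conjugacy class of $T$.

\begin{prop}\label{prop:weights}
Let $\omega$ be a weight. Then $n_\omega(T)=n_\omega(\beta T)$ for all transverse $T\leq B$ with $|T|<|L|$, whereas $n_\omega(L)>n_\omega(\beta L)$.
\end{prop}
\begin{proof}
If $|T|<|L|=\ell^4$, the isomorphism of Lemma~\ref{lem:small} induces a weight-preserving bijection between the index sets of the two sums.

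The formula $x\mapsto xy^{\lambda(x)}$ also defines an automorphism of $K/\gen z$, and this automorphism lifts $\beta$. Hence the pairs with $z\in Q$ contribute the same amount to $n_\omega(L)$ and to $n_\omega(\beta L)$. By Lemma~\ref{lem:obstruction} no other pairs contribute to $n_\omega(\beta L)$. But the complement $L\leq K$ does not contain $z$, and the pair $(L,L)$ contributes a positive amount to $n_\omega(L)$.
\end{proof}

\section{Two semidirect products}
\label{sec:groups}

In this section we construct a $p$-group with an action of $B$ which singles out the conjugacy class of $L$, and use it to define $G$ and $H$. We fix a prime $p$ with
\[
p\equiv1\pmod\ell\qquad\text{and}\qquad p\not\equiv1\pmod{\ell^2}.
\]
By Dirichlet's theorem there are infinitely many choices; the smallest case is $\ell=3$ and $p=7$. Let $\zeta\in\FF_p$ be a primitive $\ell$-th root of unity. For $j=1,2$ the element
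\[
\varepsilon_j=\ell^{-1}\sum_{i=0}^{\ell-1}\zeta^{-ij}v^i
\]
is a central idempotent of $\FF_pB$ with $v\varepsilon_j=\zeta^j\varepsilon_j$. We consider the left $\FF_pB$-modules
\[
V=\FF_pB\,\varepsilon_1\qquad\text{and}\qquad Y=\FF_pB\,(\varepsilon_1+\varepsilon_2).
\]
For a coset $i\in B/L$ let $V_i\subseteq V$ be the span of the elements $x\varepsilon_1$ with $x\in i$. Since $v\in L$, we have $V=\bigoplus_iV_i$ and $\dim V_i=\ell^3$. The group $B$ permutes the summands as it permutes $B/L$. Put
\[
W=\Lambda^2V\Big/\bigoplus_i\Lambda^2V_i .
\]

Let $P$ be the set $V\times W$ with the multiplication
\[
(x,s)(x',s')=\big(x+x',\,s+s'+\tfrac12\,x\wedge x'\big).
\]
This is a group of exponent $p$, known as the second nilpotent product of the $V_i$, and $B$ acts on it by automorphisms. The commutator of $(x,s)$ and $(x',s')$ is $(0,x\wedge x')$, and $P'=\Cen(P)=W$. The subgroups $P_i=V_i\times W$ are abelian. For a subgroup $U\leq P$ we write $\rk U=\dim_{\FF_p}U/U'$.

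\begin{lem}\label{lem:rank}
Every subgroup $U\leq P$ satisfies $\rk U\leq\ell^3+\dim W$. Equality holds if and only if $U=P_i$ for some $i\in B/L$.
\end{lem}
\begin{proof}
Let $\overline U$ be the image of $U$ in $V$, so that
\[
\rk U=\dim\overline U+\dim(U\cap W)-\dim U'.
\]
The claim is clear if $\overline U$ lies in some $V_i$. Otherwise $\overline U$ contains a vector $x=\sum x_i$ with two non-zero components, say $x_1$ and $x_2$. Suppose that $x\wedge x'=0$ in $W$. This means that $x_i\otimes x'_j=x'_i\otimes x_j$ for all $i\neq j$. Taking $(i,j)=(1,2)$ gives $x'_1=\mu x_1$ for a scalar $\mu$, and then $i=1$ gives $x'_j=\mu x_j$ for all $j\neq 1$. Thus the kernel of $x\wedge-\colon V\to W$ is the line spanned by $x$. It follows that $\dim U'\geq\dim\overline U-1$, and so $\rk U\leq1+\dim W$.
\end{proof}

\begin{con}\label{con:GH}
For an integer $m\geq0$ let $N=P\times Y^{2m}$, with the diagonal action of $B$. We define
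\[
G=N\rtimes_{\pi}K\qquad\text{and}\qquad H=N\rtimes_{\beta^{-1}\pi}K,
\]
where the subscript indicates the homomorphism $K\to B$ through which $K$ acts. The dependence on $m$ is suppressed from the notation.
\end{con}

The subgroup $N'=W$ is central in $N$. Both $N'$ and $N/N'$ are elementary abelian, and all eigenvalues of $v$ on them belong to $\{\zeta,\zeta^2\}$. As $\ell$ is odd, $v$ fixes no element of $N$ except $1$.

\begin{lem}\label{lem:fpf}
Let $\Gamma$ be one of the groups $G$ and $H$.
\begin{enumerate}
\item If $Q\leq K$ is transverse and $g\in\Gamma$ satisfies $gQg^{-1}\leq K$, then $g\in K$.
\item An element $x\in B$ with $\lambda(x)\neq0$ stabilizes no hyperplane of $N'$ or of $N/N'$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We may assume that $g\in N$. Then $[g,Q]\leq N\cap K=1$. Some element of $Q$ acts on $N$ as $v$, so $g=1$.

(ii) Otherwise $x$ acts on a one-dimensional quotient by a scalar $\mu\in\FF_p^\times$. Since $x^\ell=v^{\lambda(x)}$, the scalar $\mu^\ell$ has order $\ell$. So $\mu$ has order $\ell^2$, contrary to the choice of $p$.
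\end{proof}

There is a second way of comparing the two groups. Since $\beta$ is the identity on $\pi(K_0)$, the group
\[
G_0=N\rtimes K_0
\]
is a normal subgroup of index $\ell$ in both $G$ and $H$. Let $b'$ be the element $by\in K$, regarded as an element of $H$. It acts on $N$ through $\beta^{-1}(by)=b$. It also acts on $K_0$ as $b$ does, because $y$ is central in $K$. Hence $b\in G$ and $b'\in H$ induce \emph{the same} automorphism $\sigma$ of $G_0$, and
\begin{equation}\label{eq:ext}
G=\gen{G_0,b},\quad b^\ell=v,\qquad\qquad H=\gen{G_0,b'},\quad (b')^\ell=vz.
\end{equation}
Note also that $D$ acts trivially on $N$. Thus $D$ is normal in $G$, and $z$ is central.

\section{The isomorphism of integral group rings}
\label{sec:iso}

In this section we show that $\ZZ G\cong\ZZ H$. We write down one isomorphism over $\ZZ[1/p]$ and another over $\ZZ[1/\ell]$, and then adjust them by inner automorphisms until they agree.

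Let $R$ be a subring of $\QQ$. The automorphism $\sigma^\ell$ of $G_0$ is inner, so it acts trivially on the center $\Cen(RG_0)$. For a unit $t$ of this center we put $\Nm(t)=t\,\sigma(t)\cdots\sigma^{\ell-1}(t)$.

\begin{lem}\label{lem:norm}
Let $t\in\Cen(RG_0)^\times$ satisfy $\Nm(t)=z$. There is a ring isomorphism $RH\to RG$ which is the identity on $RG_0$ and sends $b'$ to $tb$.
\end{lem}
\begin{proof}
Conjugation by $tb$ induces $\sigma$ on $G_0$, and $(tb)^\ell=\Nm(t)\,b^\ell=vz$. By \eqref{eq:ext} we obtain a ring homomorphism. It maps $RG_0\,(b')^i$ bijectively to $RG_0\,b^i$ for each $i$.
\end{proof}

To solve the norm equation we use idempotents which are freely permuted by $\sigma$.

\begin{defn}
An idempotent is \textbf{free over} $R$ if it is of the form $\sum_{i=0}^{\ell-1}\sigma^i(h)$, where $h\in\Cen(RG_0)$ is an idempotent and the $\sigma^i(h)$ are pairwise orthogonal. We call $h$ a \textbf{generator} of it.
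\end{defn}

A sum of pairwise orthogonal free idempotents is again free.

\begin{lem}\label{lem:free}
Let $X_1\leq X_2\leq X_3\leq G_0$ be normal subgroups of $G$ such that $X_3/X_1$ is elementary abelian and $|X_3|$ is invertible in $R$. Let $\mathcal X$ be the set of maximal subgroups of $X_3$ which contain $X_1$ but not $X_2$. If $\Nor_G(X)\leq G_0$ for all $X\in\mathcal X$, then $\widehat{X_1}-\widehat{X_2}$ is free over $R$.
\end{lem}
\begin{proof}
The primitive idempotents of $\QQ X_3\widehat{X_1}\cong\QQ[X_3/X_1]$ are $\widehat{X_3}$ and the elements $\widehat X-\widehat{X_3}$ for the maximal subgroups $X$ of $X_3$ containing $X_1$. Hence there is an orthogonal decomposition
\[
\widehat{X_1}-\widehat{X_2}=\sum_{X\in\mathcal X}\big(\widehat X-\widehat{X_3}\big).
\]
By assumption, each $G$-orbit in $\mathcal X$ splits into $\ell$ orbits of $G_0$, which $\sigma$ permutes cyclically. Choose one $G_0$-orbit in each $G$-orbit. The sum of the corresponding idempotents commutes with $G_0$ and is a generator.
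\end{proof}

We abbreviate $\nu=\widehat N$ and $\eta=\widehat{\gen z}$, and we put $J=ND_4$.

\begin{cor}\label{cor:free}
The idempotent $1-\nu$ is free over $\ZZ[1/p]$, the idempotent $1-\eta$ is free over $\ZZ[1/\ell]$, and the idempotent $1-\widehat J$ is free over $\ZZ[1/p\ell]$.
\end{cor}
\begin{proof}
By Lemma~\ref{lem:fpf}(ii), we can apply Lemma~\ref{lem:free} to the triples $(1,N',N')$ and $(N',N,N)$. Adding the resulting idempotents gives the first claim.

By Lemma~\ref{lem:K}(ii), an element $x\in K$ with $\lambda(x)\neq0$ normalizes none of the groups $D_{i-1}\gen{w_iz_i^j}$. So Lemma~\ref{lem:free} applies to $(1,\gen z,D)$, which gives the second claim. It also applies to $(ND_{i-1},ND_i,ND_i\gen{w_i})$ for $i=1,\dots,4$. The sum of these four idempotents and $1-\nu$ is $1-\widehat J$.
\end{proof}

Choose generators $h_1$ of $1-\nu$ over $\ZZ[1/p]$ and $h_2$ of $1-\eta$ over $\ZZ[1/\ell]$. Since $y$ is central in $G/N$, the element $y_\nu=y\nu+1-\nu$ is a central unit of $\ZZ[1/p]G$. We set
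\begin{align*}
t_1&=y_\nu\,(zh_1+1-h_1)\in\Cen(\ZZ[1/p]G_0)^\times,\\
t_2&=zh_2+1-h_2\in\Cen(\ZZ[1/\ell]G_0)^\times.
\end{align*}
Their norms are
\[
\Nm(t_1)=(z\nu+1-\nu)\big(z(1-\nu)+\nu\big)=z,\qquad \Nm(t_2)=z(1-\eta)+\eta=z.
\]
Lemma~\ref{lem:norm} therefore provides isomorphisms
\[
\psi_1\colon\ZZ[1/p]H\to\ZZ[1/p]G\qquad\text{and}\qquad\psi_2\colon\ZZ[1/\ell]H\to\ZZ[1/\ell]G.
\]
For the rest of this section $R=\ZZ[1/p\ell]$, and we extend $\psi_1$ and $\psi_2$ to $RH$. A unit of $RG$ is called \textbf{elementary} if it is a product of elements $1+x$ with $x\in RG$ and $x^2=0$.

\begin{prop}\label{prop:conj}
There is an elementary unit $\xi\in RG$ with $\psi_1(x)=\xi\,\psi_2(x)\,\xi^{-1}$ for all $x\in RH$.
\end{prop}
\begin{proof}
Let $\Theta$ be the set of elements $\sum_{j=0}^{\ell-1}z^j\delta_j$, where the $\delta_j$ are orthogonal idempotents of $\Cen(RG_0)$ with sum $1$. This is a $\sigma$-stable subgroup of $\Cen(RG_0)^\times$. Each of its elements is a commutator of units of $RG_0$, since $v,a\in G_0$ and Lemma~\ref{lem:K}(i) gives
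\[
\sum_jz^j\delta_j=\Big[\sum_jv^j\delta_j,\ a\Big].
\]
The unit $u=t_1t_2^{-1}$ satisfies $\Nm(u)=1$ and $u\widehat J=\widehat J$, the latter because $y,z\in J$. Moreover, all $\sigma^i(u)$ lie in the coset $y_\nu\Theta$, and $y_\nu^\ell\in\Theta$.

Let $h$ be a generator of $1-\widehat J$. Put $\xi_i=\sigma^{-1}(u)\sigma^{-2}(u)\cdots\sigma^{-i}(u)$ for $0\leq i\leq\ell$, so that $\xi_0=\xi_\ell=1$, and define
\[
\xi=\widehat J+\sum_{i=0}^{\ell-1}\sigma^i(\xi_ih)\in\Cen(RG_0)^\times.
\]
Then
\[
u\,\sigma(\xi)=\widehat J+\sum_{i=1}^{\ell}\sigma^i\big(\sigma^{-i}(u)\,\xi_{i-1}h\big)=\widehat J+\sum_{i=1}^{\ell}\sigma^i(\xi_ih)=\xi .
\]
Hence $\xi\,(t_2b)\,\xi^{-1}=\xi\sigma(\xi)^{-1}t_2b=t_1b$. As $\xi$ commutes with $G_0$, it conjugates $\psi_2$ to $\psi_1$.

It remains to see that $\xi$ is elementary. The elements $b^ihb^{-j}$ with $0\leq i,j<\ell$ are matrix units. They identify $RG(1-\widehat J)$ with the ring of $\ell\times\ell$ matrices over $hRGh=RG_0h$, and $\xi(1-\widehat J)$ becomes $\diag(\xi_0h,\dots,\xi_{\ell-1}h)$. Since $\ell$ is odd,
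\[
\xi_0\xi_1\cdots\xi_{\ell-1}\in y_\nu^{\ell(\ell-1)/2}\,\Theta=\Theta .
\]
So the product of the diagonal entries is a commutator of units of $RG_0h$. By Whitehead's lemma, for units $\alpha,\alpha'$ of any ring, the matrices $\diag(\alpha,\alpha^{-1})$ and $\diag([\alpha,\alpha'],1)$ are products of elementary matrices. The same is therefore true of our diagonal matrix. Together with $\xi\widehat J=\widehat J$, this shows that $\xi$ is elementary.
\end{proof}

The last ingredient is an easy case of strong approximation.

\begin{lem}\label{lem:split}
Every elementary unit $\xi$ of $RG$ is a product $\xi'\xi''$ of a unit $\xi'$ of $\ZZ[1/p]G$ and a unit $\xi''$ of $\ZZ[1/\ell]G$.
\end{lem}
\begin{proof}
Write $\xi=\prod_k(1+x_k)$ with $x_k^2=0$, and put $\xi(n)=\prod_k(1+nx_k)$ for $n\in\ZZ$. The inverse of $1+nx_k$ is $1-nx_k$. So $\xi(n)$ is a unit of $\ZZ[1/p]G$ whenever $n$ is divisible by a sufficiently high power of $\ell$. Both $\xi(n)^{-1}\xi$ and its inverse are given by polynomials in $n$ with coefficients in $RG$ and with value $1$ at $n=1$. They therefore lie in $\ZZ[1/\ell]G$ whenever $n-1$ is divisible by a sufficiently high power of $p$. Choose $n$ satisfying both conditions and let $\xi'=\xi(n)$.
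\end{proof}

\begin{thm}\label{thm:iso}
For every $m\geq0$ there is a ring isomorphism $\psi\colon\ZZ H\to\ZZ G$.
\end{thm}
\begin{proof}
Factor the unit of Proposition~\ref{prop:conj} as in Lemma~\ref{lem:split}, and define $\psi\colon RH\to RG$ by
\begin{equation}\label{eq:psi}
\psi(x)=(\xi')^{-1}\psi_1(x)\,\xi'=\xi''\psi_2(x)\,(\xi'')^{-1}.
\end{equation}
The first expression shows that this isomorphism maps $\ZZ[1/p]H$ onto $\ZZ[1/p]G$. The second shows that it maps $\ZZ[1/\ell]H$ onto $\ZZ[1/\ell]G$. Taking intersections, it maps $\ZZ H$ onto $\ZZ G$.
\end{proof}

\section{Counting subgroups}
\label{sec:count}

In this section we prove that $s_i(G)>s_i(H)$ for $i=0,1,2$ when $m$ is large. For a transverse subgroup $T\leq B$ and $\tau\in\{0,1\}$ we put
\[
\varphi_\tau(T)=\sum_U|N:U|^\tau,
\]
where $U$ runs over the $T$-invariant subgroups of $N$. This number depends on $m$ and on the conjugacy class of $T$. The first step is to separate the roles of $K$ and $N$.

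\begin{lem}\label{lem:formula}
For each $i\in\{0,1,2\}$ there are a weight $\omega$ and a number $\tau\in\{0,1\}$, both independent of $m$, such that
\[
s_i(G)-s_i(H)=\sum_{T\leq B\ \mathrm{transverse}}\big(n_\omega(T)-n_\omega(\beta T)\big)\,\varphi_\tau(T).
\]
\end{lem}
\begin{proof}
We first dispose of the subgroups of $G_0$. Consider the bijection $G\to H$ given by $gb^j\mapsto g(b')^j$ for $g\in G_0$ and $0\leq j<\ell$. Corresponding elements induce the same automorphism of $G_0$. Corresponding pairs of elements have the same commutator, because
\[
[g_1b^j,g_2b^k]=g_1\,\sigma^j(g_2)\,\sigma^k(g_1^{-1})\,g_2^{-1},
\]
and likewise for $b'$. Hence a subgroup $X\leq G_0$ has the same conjugates in $G$ and in $H$. Also, the groups $\Nor_G(X)/X$ and $\Nor_H(X)/X$ have the same order and the same number of commuting pairs, and thus the same number of conjugacy classes. So the subgroups of $G_0$ contribute equally to $s_i(G)$ and $s_i(H)$.

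Now let $\Gamma=N\rtimes_\rho K$ with $\rho=\pi$ or $\rho=\beta^{-1}\pi$. Let $\mathcal P$ be the set of pairs $(Q,U)$ consisting of a transverse subgroup $Q\leq K$ and a $\rho(Q)$-invariant subgroup $U\leq N$. Let $\mathcal S$ be the set of pairs $(X,S)$ consisting of a subgroup $X\leq\Gamma$ not contained in $G_0$ and a Sylow $\ell$-subgroup $S$ of $X$. The map
\begin{equation}\label{eq:param}
N\times\mathcal P\to\mathcal S,\qquad\big(n,(Q,U)\big)\mapsto(nUQn^{-1},\,nQn^{-1})
\end{equation}
is bijective. Indeed, by Sylow's theorem there is an $n\in N$ with $n^{-1}Sn\leq K$, and this subgroup is transverse. The element $n$ is unique by Lemma~\ref{lem:fpf}(i), and we have $X=(X\cap N)S$.

By Lemma~\ref{lem:fpf}(i) again, $Q$ is its own normalizer in $UQ$, so that $UQ$ has exactly $|U|$ Sylow $\ell$-subgroups. Hence the number of subgroups of $\Gamma$ not contained in $G_0$ is
\[
\sum_{(Q,U)\in\mathcal P}|N:U|=\sum_Q\varphi_1(\rho Q).
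\]
For $i=0$ we accordingly take $\tau=1$, and we let $\omega(Q,E)$ be $1$ if $Q=E$ and $0$ otherwise.

Let $i\in\{1,2\}$. The conjugacy classes of subgroups not contained in $G_0$ correspond to the $\Gamma$-orbits on $\mathcal S$, and so by \eqref{eq:param} to the $K$-orbits on $\mathcal P$. Let $K_{Q,U}$ be the stabilizer of $(Q,U)$ in $K$. The Frattini argument and Lemma~\ref{lem:fpf}(i) give
\[
\Nor_\Gamma(UQ)/UQ\cong K_{Q,U}/Q.
\]
The orbit of $(Q,U)$ has $|K:K_{Q,U}|$ elements. The contribution of these subgroups to $s_i(\Gamma)$ is therefore
\[
\sum_{(Q,U)\in\mathcal P}\frac{|Q|}{|K|}\cdot\#\{\text{commuting $i$-tuples in }K_{Q,U}/Q\}.
\]
We sort the tuples according to the subgroup $E/Q$ which they generate. The subgroups $E$ that can occur are those for which $(Q,E)$ is an abelian pair and $U$ is $\rho(E)$-invariant. So we take $\tau=0$, and we let $\omega(Q,E)$ be $|Q|/|K|$ times the number of generating $i$-tuples of $E/Q$.

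In all three cases $\omega$ is a weight, and the subgroups not contained in $G_0$ contribute
\[
\sum_{(Q,E)}\omega(Q,E)\,\varphi_\tau(\rho E)
\]
to $s_i(\Gamma)$. Collecting the terms with $\rho(E)=T$ gives $\sum_Tn_\omega(T)\varphi_\tau(T)$ for $\Gamma=G$, and $\sum_Tn_\omega(\beta T)\varphi_\tau(T)$ for $\Gamma=H$.
\end{proof}

The second step is to find the growth of $\varphi_\tau(T)$ with $m$. The factor $Y^{2m}$ of $N$ was included so that this growth detects first the order of $T$, and then the number
\[
r_T=\max\{\rk U\mid U\leq P\text{ is $T$-invariant}\}.
\]
For positive functions of $m$, the symbol $\asymp$ means that their quotient stays between two positive constants.

\begin{lem}\label{lem:growth}
Let $T\leq B$ be transverse of index $\iota$, and let $\tau\in\{0,1\}$. Then
\[
\varphi_\tau(T)\asymp p^{\,2\ell^8\iota\,m^2+(\iota\,r_T+2\ell^8\tau)\,m}.
\]
\end{lem}
\begin{proof}
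The algebra $\FF_pT(\varepsilon_1+\varepsilon_2)$ is semisimple of dimension $2|T|/\ell=2\ell^8/\iota$, and $Y$ is a free module of rank $\iota$ over it. Write the algebra as a product of matrix algebras $M_{d_\alpha}(\FF_{q_\alpha})$, with simple modules $S_\alpha$ of cardinality $q_\alpha^{d_\alpha}$. Then
\begin{equation}\label{eq:wedderburn}
\prod_\alpha q_\alpha^{d_\alpha^2}=p^{2\ell^8/\iota}\qquad\text{and}\qquad Y^{2m}\cong\bigoplus_\alpha S_\alpha^{2k_\alpha},\quad k_\alpha=m\iota d_\alpha .
\end{equation}

By Goursat's lemma, the $T$-invariant subgroups $U$ of $P\times Y^{2m}$ correspond bijectively to triples consisting of a $T$-invariant subgroup $U_1\leq P$, a submodule $Y_1\subseteq Y^{2m}$, and a $T$-equivariant homomorphism $U_1\to Y^{2m}/Y_1$. Here $U_1$ is the projection of $U$ to $P$ and $Y_1=U\cap Y^{2m}$, and we have $|N:U|=|P:U_1|\cdot|Y^{2m}/Y_1|$.

Fix $U_1$. The eigenvalues of $v$ on $U_1/U_1'$ belong to $\{\zeta,\zeta^2\}$. Hence $U_1/U_1'\cong\bigoplus_\alpha S_\alpha^{a_\alpha}$ for integers $a_\alpha$ independent of $m$, and
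\begin{equation}\label{eq:rank}
\prod_\alpha q_\alpha^{a_\alpha d_\alpha}=p^{\rk U_1}.
\end{equation}
If $Y^{2m}/Y_1\cong\bigoplus_\alpha S_\alpha^{j_\alpha}$, there are $\prod_\alpha q_\alpha^{a_\alpha j_\alpha}$ equivariant homomorphisms from $U_1$ to it. The submodules $Y_1$ with such a quotient correspond to families of subspaces of codimension $j_\alpha$ in $\FF_{q_\alpha}^{2k_\alpha}$. The number of subspaces of codimension $j$ in $\FF_q^{2k}$ lies between $q^{j(2k-j)}$ and $4q^{j(2k-j)}$. So the contribution of $U_1$ to $\varphi_\tau(T)$ is
\[
\asymp\ \prod_\alpha\ \sum_{j=0}^{2k_\alpha}q_\alpha^{\,j(2k_\alpha-j)+c_\alpha j},\qquad\text{where }c_\alpha=a_\alpha+\tau d_\alpha .
\]
Substituting $j=k_\alpha+n$ turns the inner sum into
\[
q_\alpha^{\,k_\alpha^2+c_\alpha k_\alpha}\sum_{n=-k_\alpha}^{k_\alpha}q_\alpha^{-n^2+c_\alpha n}\ \asymp\ q_\alpha^{\,k_\alpha^2+c_\alpha k_\alpha}.
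\]
By \eqref{eq:wedderburn} and \eqref{eq:rank},
\[
\prod_\alpha q_\alpha^{\,k_\alpha^2+c_\alpha k_\alpha}=p^{\,2\ell^8\iota\,m^2+(\iota\rk U_1+2\ell^8\tau)\,m}.
\]
The set of possible $U_1$ is finite and independent of $m$, and summing over it proves the lemma.
\end{proof}

\begin{thm}\label{thm:count}
For all sufficiently large $m$ we have $s_i(G)>s_i(H)$ for $i=0,1,2$. In particular, $G$ has more subgroups and more conjugacy classes of subgroups than $H$.
\end{thm}
\begin{proof}
Consider the sum in Lemma~\ref{lem:formula}. Its coefficients $n_\omega(T)-n_\omega(\beta T)$ do not depend on $m$. By Proposition~\ref{prop:weights} they vanish for $|T|<|L|$.

We claim that $\varphi_\tau(T)/\varphi_\tau(L)\to0$ as $m\to\infty$ whenever $|T|\geq|L|$ and $T$ is not conjugate to $L$. If $|T|>|L|$, this follows by comparing the coefficients of $m^2$ in Lemma~\ref{lem:growth}. If $|T|=|L|$, these coefficients agree. In that case $T$ has no fixed point on $B/L$, so it stabilizes none of the $P_i$, whereas $L$ stabilizes one of them. Lemma~\ref{lem:rank} gives $r_T<r_L$, and the claim follows by comparing the coefficients of $m$.

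The conjugates of $L$ all contribute the same term. Hence
\[
\lim_{m\to\infty}\frac{s_i(G)-s_i(H)}{\varphi_\tau(L)}=|B:\Nor_B(L)|\cdot\big(n_\omega(L)-n_\omega(\beta L)\big),
\]
and this is positive by Proposition~\ref{prop:weights}.
\end{proof}

Together with Theorem~\ref{thm:iso}, this answers the question from the introduction.

\begin{cor}\label{cor:burnside}
There are finite solvable groups $G$ and $H$ with $\ZZ G\cong\ZZ H$ whose Burnside rings are not isomorphic, not even as abelian groups. Their tables of marks have different sizes, and so do their subgroup lattices.
\end{cor}

\section{Counting automorphisms}
\label{sec:aut}

In this section we compare the automorphism groups of $G$ and $H$. Here no assumption on $m$ is needed.

The group $B$ acts faithfully on $N/\Cen(N)=V$: if $x\varepsilon_1=\varepsilon_1$, then $x\in\gen v$, and $v$ acts as $\zeta$. We may thus regard $B$ as a subgroup of $\Aut(N)$. An automorphism of $B$ is called \textbf{realizable} if it is induced by conjugation with an element of $\Aut(N)$ normalizing $B$.

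\begin{lem}\label{lem:realizable}
Let $\gamma$ be an automorphism of $B$.
\begin{enumerate}
\item If $\gamma$ is realizable, then $\lambda\gamma=\lambda$, and $\gamma(L)$ is conjugate to $L$.
\item If $\gamma(v)=v$ and $\gamma(L)=L$, then $\gamma$ is realizable.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The element $v$ is the only element of $B$ acting on $N/\Cen(N)$ as the scalar $\zeta$. So $\gamma(v)=v$, and Lemma~\ref{lem:K}(iii) gives $\lambda\gamma=\lambda$. An abelian subgroup $U$ of $P$ has order $p^{\rk U}$. By Lemma~\ref{lem:rank}, the abelian subgroups of largest order in $N$ are therefore the groups $P_i\times Y^{2m}$. These are permuted by $\Aut(N)$, and their stabilizers in $B$ are the conjugates of $L$.

(ii) The linear extension of $\gamma$ to $\FF_pB$ fixes $\varepsilon_1$ and $\varepsilon_2$. It thus preserves $V$ and $Y$, and it permutes the $V_i$. So it induces an automorphism of $N$, and conjugation with this automorphism restricts to $\gamma$ on $B$.
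\end{proof}

\begin{thm}\label{thm:aut}
For every $m\geq0$ we have $|\Aut(G)|=(\ell-1)\,|\Aut(H)|$.
\end{thm}
\begin{proof}
Let $\Gamma=N\rtimes_\rho K$ be one of the two groups. By Lemma~\ref{lem:fpf}(i) it has $|N|$ Sylow $\ell$-subgroups, and $\Aut(\Gamma)$ permutes them transitively. The stabilizer of $K$ consists of the pairs $(\phi,\alpha)\in\Aut(N)\times\Aut(K)$ with $\phi\rho(x)\phi^{-1}=\rho(\alpha x)$ for all $x\in K$. Let $\mathcal A_\Gamma\leq\Aut(K)$ be the group of all $\alpha$ which occur, and let $C$ be the centralizer of $B$ in $\Aut(N)$. Then
\[
|\Aut(\Gamma)|=|N|\cdot|C|\cdot|\mathcal A_\Gamma|.
\]

Let $\mathcal A$ be the group of automorphisms $\alpha$ of $K$ which preserve $D$, and write $\bar\alpha$ for the induced automorphism of $B$. Since $\ker\rho=D$, we have
\[
\mathcal A_G=\{\alpha\in\mathcal A\mid\bar\alpha\text{ is realizable}\},\qquad
\mathcal A_H=\{\alpha\in\mathcal A\mid\beta^{-1}\bar\alpha\beta\text{ is realizable}\}.
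\]
As $\Cen(K)=\gen y$, there is a homomorphism $\chi\colon\mathcal A\to\FF_\ell^\times$ with $\bar\alpha(y)=y^{\chi(\alpha)}$. If $\alpha$ lies in $\mathcal A_G$ or $\mathcal A_H$, then $\bar\alpha$ preserves $\lambda$ by Lemma~\ref{lem:realizable}(i). Hence $\bar\alpha\beta\bar\alpha^{-1}=\beta^{\chi(\alpha)}$, that is,
\begin{equation}\label{eq:commute}
\beta^{-1}\bar\alpha\beta=\beta^{\chi(\alpha)-1}\bar\alpha .
\end{equation}
In particular, $\mathcal A_G\cap\ker\chi=\mathcal A_H\cap\ker\chi$. It now suffices to show that $\chi$ is surjective on $\mathcal A_G$ and trivial on $\mathcal A_H$.

For $n$ prime to $\ell$, let $\alpha$ be the automorphism of $K=A\rtimes L$ which is the $n$-th power map on $A$ and the identity on $L$. It lies in $\mathcal A_G$ by Lemma~\ref{lem:realizable}(ii), and $\chi(\alpha)=n$.

Finally, let $\alpha\in\mathcal A_H$. By \eqref{eq:commute} and Lemma~\ref{lem:realizable}(i), the group $\bar\alpha(L)$ is conjugate to $\beta^{1-\chi(\alpha)}(L)$. It is the image of the transverse subgroup $\alpha(L)\leq K$, which does not contain $z$ because $\gen z$ is characteristic in $K$. Lemma~\ref{lem:obstruction}, applied with $Q=E=\alpha(L)$, forces $\chi(\alpha)=1$.
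\end{proof}

Combining the examples for different primes shows that a single group ring is compatible with any number of values of our invariants.

\begin{cor}\label{cor:many}
For every $k\geq1$ there are finite solvable groups $\Gamma_0,\dots,\Gamma_k$ with isomorphic integral group rings such that each of $s_0(\Gamma_j)$, $s_1(\Gamma_j)$, $s_2(\Gamma_j)$, and $|\Aut(\Gamma_j)|$ is strictly increasing in $j$.
\end{cor}
\begin{proof}
Choose $k$ pairwise disjoint pairs of primes $\{\ell,p\}$ as in \S\ref{sec:groups}. Let $(G_1,H_1),\dots,(G_k,H_k)$ be corresponding groups satisfying Theorem~\ref{thm:count}, and put
\[
\Gamma_j=G_1\times\dots\times G_j\times H_{j+1}\times\dots\times H_k .
\]
The group ring of a product is the tensor product of the group rings, and the four invariants are multiplicative on products of groups of coprime orders.
\end{proof}

\section{Spherical group rings and genuine equivariant spectra}
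\label{sec:sphere}

In this final section we lift Theorem~\ref{thm:iso} to the sphere spectrum $\Sph$. We write $\Sp$ for the $\infty$-category of spectra \cite{lurie} and $\Sph[X]=\Sigma^\infty_+X$ for a set $X$. For a finite group $\Gamma$ with classifying space $\mathrm B\Gamma$, the spectrum $\Sph[\Gamma]$ is an $\mathbb E_1$-ring, and its modules are the objects of $\Fun(\mathrm B\Gamma,\Sp)$.

The lift exists because the bimodule defined by $\psi$ is built from permutation modules. Let $M$ be the abelian group $\ZZ G$ with the action of $G\times H$ given by $(g,g')\cdot x=g\,x\,\psi(g')^{-1}$.

\begin{lem}\label{lem:perm}
The module $M$ is a direct summand of $\ZZ X$ for a finite $(G\times H)$-set $X$.
\end{lem}
\begin{proof}
Let $R=\ZZ[1/p]$. By \eqref{eq:psi}, the module $R\otimes M$ is isomorphic to $RG$ with $H$ acting through $\psi_1$. This is the direct sum of $RG\nu$ and $RG(1-\nu)$. Since $\psi_1(b')\nu=yb\nu$, the basis $\{x\nu\mid x\in K\}$ of the first summand is permuted by $G\times H$. The second summand is
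\[
\bigoplus_{0\leq i,j<\ell}\sigma^i(h_1)\,RG\,\sigma^j(h_1).
\]
The group $G\times H$ permutes these $\ell^2$ terms transitively, with stabilizer $G_0\times G_0$. So the second summand is induced from $h_1RGh_1=RG_0h_1$, which is a summand of the permutation module $RG_0$ for $G_0\times G_0$. Thus $R\otimes M$ is a summand of a permutation module.

The same argument applies over $\ZZ[1/\ell]$ with $\psi_2,\eta,h_2$ in place of $\psi_1,\nu,h_1$, because $\psi_2(b')\eta=b\eta$. Clearing denominators, we see that a power of $p$ and a power of $\ell$, as endomorphisms of $M$, both factor through permutation modules over $\ZZ$. The identity is an integral linear combination of these two.
\end{proof}

\begin{lem}\label{lem:lift}
Let $\Gamma$ be a finite group and let $M$ be a direct summand of $\ZZ X$ for a finite $\Gamma$-set $X$. There is a connective spectrum $\widetilde M\in\Fun(\mathrm B\Gamma,\Sp)$ whose integral homology is the $\Gamma$-module $M$, concentrated in degree zero.
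\end{lem}
\begin{proof}
We first note that every equivariant endomorphism of $\ZZ X$ is induced by an endomorphism of $\Sph[X]$ in $\Fun(\mathrm B\Gamma,\Sp)$. Decompose the source into orbits and use the adjunction between induction and restriction. It then suffices to realize, for a subgroup $\Gamma_1\leq\Gamma$, each $\Gamma_1$-invariant element of $\ZZ X$ by a $\Gamma_1$-equivariant map $\Sph\to\Sph[X]$. Such an element is a linear combination of sums over $\Gamma_1$-orbits $O\subseteq X$. The sum over $O$ is realized by the diagonal $\Sph\to\prod_O\Sph\simeq\Sph[O]$.

Now lift the projection of $\ZZ X$ onto $M$ to an endomorphism of $\Sph[X]$. Let $\widetilde M$ be the colimit of the sequence $\Sph[X]\to\Sph[X]\to\cdots$ obtained by iterating this lift. Homology commutes with sequential colimits, so $\widetilde M$ has the required properties.
\end{proof}

\begin{thm}\label{thm:sphere}
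For every $m\geq0$ the $\mathbb E_1$-rings $\Sph[G]$ and $\Sph[H]$ are equivalent.
\end{thm}
\begin{proof}
By the two lemmas, the $(G\times H)$-module $M$ is realized by a connective spectrum $\widetilde M$. The element $1\in M=\pi_0\widetilde M$ defines a map $\Sph[G]\to\widetilde M$ in $\Fun(\mathrm BG,\Sp)$. It is a homology isomorphism of connective spectra, and hence an equivalence. The action of $H$ on $\widetilde M$ therefore gives a map of $\mathbb E_1$-rings
\[
\Sph[H]\to\End_{\Fun(\mathrm BG,\Sp)}(\widetilde M)\simeq\Sph[G]^{\mathrm{op}}.
\]
On $\pi_0$ it sends $g'\in H$ to $\psi(g')^{-1}$, so it is bijective there. Source and target are finite sums of copies of $\Sph$, and so the map is an equivalence. Finally, inversion in $G$ identifies $\Sph[G]^{\mathrm{op}}$ with $\Sph[G]$.
\end{proof}

\begin{cor}\label{cor:genuine}
Let $m$ be sufficiently large.
\begin{enumerate}
\item For every presentable stable $\infty$-category $\mathcal C$ there is an equivalence
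\[
\Fun(\mathrm BG,\mathcal C)\simeq\Fun(\mathrm BH,\mathcal C).
\]
\item The categories of Mackey functors for $G$ and for $H$ are not equivalent. The homotopy categories of genuine $G$-spectra and genuine $H$-spectra are not equivalent as triangulated categories.
\end{enumerate}
\end{cor}
\begin{proof}
(i) For $\mathcal C=\Sp$ this follows from Theorem~\ref{thm:sphere}. The general case follows from the equivalence $\Fun(\mathrm B\Gamma,\mathcal C)\simeq\Fun(\mathrm B\Gamma,\Sp)\otimes\mathcal C$, where $\otimes$ is the tensor product of presentable $\infty$-categories \cite[\S4.8]{lurie}.

(ii) An equivalence of either kind is additive. It therefore restricts to the rational objects, that is, to those on which all non-zero integers act invertibly. By the facts recalled in \S\ref{sec:review}, the indecomposable rational objects (taken up to suspension in the case of spectra) correspond to the simple modules of the algebra \eqref{eq:mackey}, and they have the same endomorphism rings. The algebras \eqref{eq:mackey} for $G$ and $H$ would thus have isomorphic centers. This contradicts the inequality $s_2(G)>s_2(H)$ of Theorem~\ref{thm:count}.
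\end{proof}

\end{document}
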